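# Fully Dynamic Vertex Connectivity in poly(k, log n) Time via Dynamic Local Cut Algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider an undirected graph undergoing edge insertions and deletions. We wish to know whether two given vertices are joined by $k$ internally disjoint paths, and whether the whole graph is $k$-vertex connected. Polylogarithmic update time has long been known for $k=2$. For every $k\ge 3$, the best known update time was at least linear in $n$.

We present a randomized algorithm whose amortized update and query time is polynomial in $k$ and $\log n$. It works against an adaptive adversary and maintains:

1. the connectivity of any queried pair up to the threshold $k$, with a minimum separator;
2. the global vertex connectivity up to $k$, with a minimum vertex cut;
3. the corresponding values for edge connectivity.

Under the OMv conjecture, the polynomial dependence on $k$ cannot be removed for global vertex connectivity. The algorithm uses local cut algorithms to maintain a hierarchy of exact vertex sparsifiers in which the effects of an update add up over the levels instead of multiplying.

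## 1 Introduction

We study small vertex cuts in a graph that changes over time. Let $\kappa(x,y)$ be the maximum number of internally vertex-disjoint $x$–$y$ paths in an undirected graph $G$, and let $\kappa(G)$ be its vertex connectivity. Forster, Nanongkai, Saranurak, Yang and Yingchareonthawornchai [FNSYY20] used *local* cut algorithms, which search for a cut near a seed without reading the whole graph, to decide whether $\kappa(G)\ge k$ in $\tilde O(m+nk^3)$ time. This is $\mathrm{poly}(k,\log n)$ time per edge. We prove a bound of the same form per *update*.

**Theorem 1.1 (Main Result).** There is a randomized (Monte Carlo) algorithm that preprocesses an $n$-vertex $m$-edge undirected graph and an integer $k$ in $(m+n)\,\mathrm{poly}(k,\log n)$ time, and then supports the following operations in amortized time $\mathrm{poly}(k,\log n)$.

- Insert or delete an edge.
- Given $x\ne y$, return $\min\{k,\kappa(x,y)\}$. If $x,y$ are nonadjacent and $\kappa(x,y)<k$, also return a minimum $x$–$y$ separator.

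The guarantees hold with high probability over any sequence of $\mathrm{poly}(n)$ operations, even an adaptively chosen one.

**Theorem 1.2.** Within the same bounds, for $k<n$, one can maintain $\min\{k,\kappa(G)\}$, and a minimum vertex cut whenever $\kappa(G)<k$. Pairwise and global edge connectivity up to $k$ can also be maintained within these bounds.

The degree of the polynomial is large, and we do not try to reduce it.

**Dynamic Vertex Connectivity.** Table 1 summarizes earlier work. Already for $k=3$, the best fully dynamic bound was the $O(n)$ of Eppstein et al. [EGIN97]. Adena, Henzinger, Kern and Rutschmann [AHKR26] recently asked for $\tilde O(\mathrm{poly}(\kappa))$ time under insertions alone or deletions alone, and achieved it for insertions. Theorem 1.2 handles both kinds of update together.

| Threshold | Updates | Update time | Reference |
|---|---|---|---|
| $k=2$ | fully dynamic | $\mathrm{polylog}(n)$ | [HLT01, HNRS25] |
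| $k=3$ | fully dynamic | $O(n)$ | [EGIN97] |
| $k=4$ | fully dynamic | $O(n\alpha(n))$ | [EGIN97] |
| any $k$ | fully dynamic | $O(n^{1.575}+nk^2)$ | [San07] |
| any $k$ | insertions only | $O(k^4\log^2 n)$ | [AHKR26] |
| any $k$ | fully dynamic | $\mathrm{poly}(k,\log n)$ | **here** |

*Table 1: Algorithms for maintaining $k$-vertex connectivity of an undirected graph.*

Under the OMv conjecture, polylogarithmic time is impossible when $\kappa(G)=\Theta(n)$ [AHKR26]. For directed graphs there are polynomial conditional lower bounds already at $k=1$ [AW14].

**Dynamic Edge Connectivity.** Update time $n^{o(1)}$ was known for pairwise queries when $k=(\log n)^{o(1)}$ [JS21]. For the global problem it was known in the same range [JST24], and later up to $k=2^{\Theta(\log^{3/4-\delta}n)}$ for any constant $\delta>0$ [EHL26]. Polylogarithmic time is known for $k=2$, now also in the worst case [HLT01, MPY26]. The algorithms of [JS21, JST24, EHL26] are deterministic, whereas ours is not.

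**Techniques.** Like Jin and Sun [JS21], we maintain a hierarchy of ever smaller graphs that preserve small cuts; static sparsifiers of this kind appear in [CDK+21, Liu20, SY22]. In such hierarchies one change at a level normally causes several changes at the next, which leads to $n^{o(1)}$ bounds at best.

Each of our levels partitions its input into *clusters*, which are replaced by one hyperedge, and *chips*, which are replaced by a small gadget. A change falls into a single part and causes essentially one change at the next level. Three facts keep the remaining costs under control.

1. Clusters are subdivided only when a potential pays for it. Dynamic local cut algorithms find the places where this is necessary (Sections 3 and 4).
2. When a level cuts through a gadget, the cut is pushed down into the chip that the gadget represents. This keeps the parts nested, and it costs the lower levels less than the upper level gains (Section 6).
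3. A few high-degree vertices may have very many chips attached. Most of these chips are redundant and are put to sleep (Section 5).

Several ingredients come from earlier work. We use cut covering [KW20] and the cut-matching game [KRV09] as black boxes. We adapt the following ideas:

- local cuts with volume slack [FNSYY20];
- expander trimming [SW19], boundary-linked clusters [GRST21] and maintenance by sparse cuts [HKPW23];
- dynamic load balancing [SaW20];
- protrusion replacement [BFL+16], and edges between vertices with many common neighbors [Bod96].

The uncrossing in Section 4 is related to Quanrud's shrink-wrapping [Qua25]. A hierarchy that avoids multiplicative losses was used for plain connectivity in [MP25].

**Organization.** Section 2 fixes notation. Section 3 develops the local cut algorithms. Sections 4 and 5 treat clusters and chips, and Section 6 assembles the hierarchy. Section 7 proves the two theorems.

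## 2 Preliminaries

We assume $k\le n$. Let $\ell=\Theta(\log n)$ be large enough that every size and count below is less than $2^{\ell-1}$.

A *hypergraph* $K$ is a multiset of nonempty subsets of $V=V(G)$, called edges. An edge of size one is a *loop*. An *incidence* is a pair $(v,e)$ with $v\in e$, and a *change* inserts or deletes one incidence. Two vertices are adjacent if some edge contains both.

For $U\subseteq K$, let $\|U\|=\sum_{e\in U}|e|$ be its size, let $V(U)$ be its vertex set, and let $\partial U=V(U)\cap V(K\setminus U)$. The function $|\partial\cdot|$ is symmetric and submodular, so
$$|\partial(X\setminus Y)|+|\partial(Y\setminus X)|\le|\partial X|+|\partial Y|.\tag{1}$$
For $I\subseteq V(K)$, let $E(I)$ be the set of edges meeting $I$. Put $N(I)=V(E(I))\setminus I$ and $\mathrm{vol}(I)=\|E(I)\|$.

The *torso* of $K$ on a vertex set $B$ is the graph on $B$ that joins $u$ and $v$ if $K$ has a $u$–$v$ path with no internal vertex in $B$. For $B'\subseteq B$, the torso on $B$ determines the torso on $B'$.

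A *separation* of $K$ is a partition $(L,S,R)$ of $V$ such that no edge meets both $L$ and $R$. Its *separator* is $S$ and its *order* is $|S|$. We call $K'$ a *$(T,k)$-sparsifier* of $K$ if both of the following hold.

- **(S1)** Every separation of $K$ of order less than $k$ agrees on $T$ with a separation of $K'$ of no larger order.
- **(S2)** Every separation $(L,S,R)$ of $K'$ agrees on $T$ with a separation of $K$ whose separator is contained in $S$.

This relation is transitive. Our only uses of randomness are the next two results.

**Theorem 2.1** ([KW20]; Corollary 1 of arXiv:1111.2195). Given a graph and a vertex set $X$, one can find in randomized polynomial time a set of $O(|X|^3)$ vertices that contains, for all $A,B,D\subseteq X$, a minimum $(A,B)$-vertex cut of the graph with $D$ deleted. Cuts may intersect $A\cup B$. The failure probability is exponentially small in the number of vertices.

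**Theorem 2.2** ([KRV09]). There is a randomized strategy for the following game on an even number of tokens. In each of $r=\mathrm{poly}(\ell)$ rounds, it splits the tokens into two halves and receives an arbitrary perfect matching between them. With high probability, every set $B$ of at most half the tokens is left by at least $|B|/2$ matching edges. The strategy takes $\mathrm{poly}(\ell)$ time per token.

Padding with isolated vertices in Theorem 2.1, and repeating the game in Theorem 2.2, makes each failure probability an arbitrarily small inverse polynomial in $n$. Each call uses fresh random bits and has this guarantee on every input. We assume from now on that all calls succeed. Nothing else depends on how the operations are chosen.

## 3 Local Cuts in Dynamic Hypergraphs

This section gives three data structures for a hypergraph $K$ that starts empty and undergoes changes.

### 3.1 A Local Cut Detector

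**Lemma 3.1.** Let $\pi$ and $1/\varepsilon$ be positive integers. Give each edge a gain $g(e)$, possibly negative, and each vertex a price $p(v)\in[0,\pi]$. All are multiples of $\varepsilon$ and initially zero. There is a deterministic data structure that handles a change, or an alteration of one gain or price by $\varepsilon$, in amortized time $\mathrm{poly}(\ell,\pi,1/\varepsilon)$. On request it either

- certifies that $g(U)\le p(\partial U)+\varepsilon\|U\|$ for all $U\subseteq K$, or
- reports in $O(z)$ time a set $U$ and a positive integer $z\ge\|U\|$ with $g(U)\ge p(\partial U)+\varepsilon z/(20\ell)$.

*Proof.* Let $h=\Theta(\ell^2\pi/\varepsilon)$ be a sufficiently large integer, and put $s=5\ell h/\varepsilon$.

*The network.* Give each incidence an $\ell$-bit name. Each edge $e$ has a node $e$ with supply $s\,g(e)$. It has two binary tries of depth $\ell$ on the names of its incidences, one directed away from $e$ and one toward $e$. Each vertex $v$ has an arc $v^-\to v^+$ of capacity $s\,p(v)$, a trie on its incidences directed toward $v^-$, and one directed away from $v^+$. Identify leaves so that each incidence $(v,e)$ gives a path from $e$ to $v^-$ and a path from $v^+$ to $e$.

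The weight $w(x)$ of a node in an edge's trie is the number of leaves below it, so $w(e)=|e|$. All other nodes have weight one. A trie arc has capacity $s\pi$ times the weight of its endpoint farther from the root. Thus each node $x$ has at most four arcs, each of capacity at most $s\pi w(x)$.

*Balancing.* We maintain an integral flow that respects capacities but need not be conserved. The *load* of a node is its supply plus inflow minus outflow. Its *height* is its load divided by its weight, clamped to $[0,h]$. While a residual arc descends by at least two in height, we push one unit along it.

Give node $x$ the potential $\sum_{j=1}^{\mathrm{load}(x)}\min\{h,j/w(x)\}$, which is zero for nonpositive load. Each push lowers the total potential by at least one. An operation alters $O(\ell)$ capacities by at most $s\pi$, alters $O(\ell)$ weights by one, or alters one supply by $s\varepsilon$. After flows are truncated to the new capacities, the potential has risen by $\mathrm{poly}(\ell,\pi,1/\varepsilon)$. As degrees are bounded, this gives the update time.

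*Certifying.* Suppose all heights are below $h$, and fix $U$. Let $X$ consist of:

- both tries of each edge in $U$;
- the paths from these edges to the nodes $v^-$;
- the trie rooted at $v^+$, for each $v\in V(U)\setminus\partial U$.

Then $w(X)\le5\ell\|U\|$, and the only arcs leaving $X$ are $v^-\to v^+$ for $v\in\partial U$. Hence $s\,g(U)\le5\ell h\|U\|+s\,p(\partial U)$, as required.

*Reporting.* Otherwise, grow a breadth-first ball in the residual network from a node of height $h$. At some radius at most $h/4$, the last layer has at most an $O(\ell/h)$ fraction of the weight of the ball $X$. Stop there and put $z=w(X)$.

All heights in $X$ are at least $h/2$, so its load is at least $hz/2$. The residual capacity leaving $X$ is at most $4s\pi\cdot O(\ell/h)\,z\le hz/4$. Therefore the supply of $X$ exceeds the capacity leaving $X$ by at least $hz/4$.

Let $U$ be the set of edges whose nodes lie in $X$; then $\|U\|\le z$. For each $v\in\partial U$, choose a path $e\to v^-\to v^+\to e'$ with $e\in U$ and $e'\notin U$. Each such path leaves $X$, and the network can carry $s\,p(v)$ units along all of them at once. So the capacity leaving $X$ is at least $s\,p(\partial U)$. Dividing by $s$ proves the claim. ∎

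### 3.2 Sparse Cuts

**Lemma 3.2.** Let $c$ be a positive integer. There is a data structure that on request either

- certifies that $\|U\|\le9rc\,|\partial U|$ for all $U$ with $\|U\|\le\|K\|/2$, or
- reports a nonempty $U$ with $\|U\|\le\|K\|/2$ and $c|\partial U|\le2\|U\|$.

Its total time is $\mathrm{poly}(c,\ell)$ times the number of changes and requests plus the total size of the reported sets.

*Proof.* *Building an embedding.* Let $W=\|K\|$ and $\theta=W/(1000r^2\ell)$. Place two tokens per incidence on its edge, and play the game of Theorem 2.2.

In each round, use arcs $e\to v^-\to v^+\to e$ of capacity $c$. Tokens of the first half are unit sources and tokens of the second half are unit sinks. Run $O(cW/\theta)$ phases of Dinic's algorithm. The total capacity is $O(cW)$, so either the flow is maximum or some cut between distance layers has residual capacity at most $\theta/2$.

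If the flow has value less than $W-\theta$, we obtain a cut of capacity less than $W-\theta/2$. For the edges $U$ on its source side, this implies
$$c|\partial U|+\theta/2<2\min\{\|U\|,W-\|U\|\}.$$
Report the smaller side. Its size is at least $\theta/4$, which pays for the attempt.

Otherwise, match tokens along a path decomposition of the flow, and complete the matching by at most $\theta$ *fake* edges. If all rounds succeed, store the paths.

*Maintaining it.* Call a token *bad* if it is new, or if one of its matching edges is fake, uses a deleted incidence, or leads to a deleted token. Initially at most $W/(500r\ell)$ tokens are bad, and each change adds $O(cr)$. Discard the embedding once more than $W/(250r\ell)$ tokens are bad or more than $W/10$ changes have occurred. A new one is built at the next request, and the changes pay for it.

Meanwhile run Lemma 3.1 with $\varepsilon=1/(5r)$, all prices $c$, and $g(e)$ equal to the number of bad tokens on $e$. A reported set has $c|\partial U|\le g(U)\le2\|U\|$. It also has $\|U\|\le z\le100r\ell\,g(U)\le0.4W\le\|K\|/2$. We report it.

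Suppose instead that the detector certifies. Let $\|U\|\le\|K\|/2$, and let $B$ be the set of original tokens on $U$. Since $|B|\le1.1W$, at least $|B|/4$ matching edges leave $B$. Each is incident with a bad token of $B$ or has an intact path through $\partial U$. Thus $|B|/4\le r\,g(U)+rc|\partial U|$, and
$$2\|U\|\le|B|+g(U)\le5r\,g(U)+4rc|\partial U|\le9rc|\partial U|+\|U\|.\qquad∎$$

### 3.3 Groups

Fix an integer $q\ge2k$ and put $Q=(3k+1)(2q+1)$. Call a vertex set $L$ *small* if $|N(L)|<k$ and $\mathrm{vol}(L)\le q$. In this subsection every vertex of $K$ carries a loop. Our goal is a partition of the edges such that a connected small set meets only $\mathrm{poly}(k)$ parts, however large $q$ is.

**Lemma 3.3.** There is a deterministic data structure, with amortized time $\mathrm{poly}(Q,\ell)$ per change, that maintains a partition of $K$ into *groups*. Each group $X$ is either *regular*, meaning $|\partial X|\le3k$ and $\|X\|\le Q$, or a single *wide* edge with more than $3k$ vertices. Let $a(v)$ be the number of groups $X$ with $v\in\partial X$. Then every connected small set $L$ satisfies $a(L)\le A$, for a fixed integer $A=O(k^{12})$.

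We need two subroutines. The first is a deterministic local cut algorithm with the same kind of volume slack as in [FNSYY20].

**Lemma 3.4.** Given a set $F$ of at most $Q$ vertices, in $\mathrm{poly}(Q)$ time we can either

- find $I\supseteq F$ with $|N(I)|\le3k$ and $\mathrm{vol}(I)\le Q$, or
- *reject* $F$, certifying that no $I\supseteq F$ has $|N(I)|\le3k$ and $\mathrm{vol}(I)\le2q$.

*Proof.* Use infinite arcs $v^+\to e\to v^-$ for incidences, arcs $v^-\to v^+$ of capacity $2q+1$, and an arc of capacity $|e|$ from each $e$ to a sink. Augment from $\{v^+:v\in F\}$ one unit at a time. Each search stops at the first edge whose sink arc is unsaturated, so it explores edges of total size at most $Q$.

A set $I\supseteq F$ defines a cut of capacity $(2q+1)|N(I)|+\mathrm{vol}(I)$. Hence we may reject when the flow reaches $Q$. If the flow stops earlier, return $I=\{v:v^+\text{ is reachable}\}$, whose cut has capacity less than $Q$. ∎

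The second subroutine tells us when a rejection must be reconsidered.

**Lemma 3.5.** There is a deterministic procedure that *alerts* vertices, using amortized $\mathrm{poly}(q,\ell)$ time and alerts per change, with the following guarantee. If $F$ was rejected and none of its vertices has been alerted since, then no small set contains $F$.

*Proof.* For $j=0,\dots,\ell$, *window $j$* restarts after every $2^j$ changes. Window $\ell$ never restarts. At a restart, a copy $K_j$ is made equal to $K$, with zero gains, and a set $T_j$ is emptied. We run Lemma 3.1 on $K_j$ with prices $2$ and $\varepsilon=1/(2q)$.

To *damage* a vertex means to add it to $T_j$ and ensure that it has an extra loop of gain one in $K_j$. When an incidence $(v,e)$ is inserted into or deleted from $K$, we damage $v$ and delete that incidence from $K_j$ if it is present. If $e$ remains in $K_j$, we raise its gain by one. Then, while the detector reports a set $U$, we delete $U$ from $K_j$, add $V(U)$ to $T_j$, and damage the vertices of $\partial U$.

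A change adds at most two to the total gain in $K_j$. A report lowers it by at least $\varepsilon z/(20\ell)$. So a window modifies only $2^j\,\mathrm{poly}(q,\ell)$ incidences and vertices, and a restart needs only that many operations to bring $K_j$ up to date.

We alert a vertex when it enters any $T_j$. We also alert all of $T_{j+1}$ when window $j$ restarts.

Let $F$ be as in the statement. Since $T_0$ is empty between changes, there is a largest $j$ with $F\cap T_j=\emptyset$. If $j<\ell$, some vertex of $F$ lies in $T_{j+1}$. It was alerted on entering that set and at every later restart of window $j$. So, whether or not $j<\ell$, the set $F$ was rejected during the current window $j$.

Suppose $L\supseteq F$ is small. The edges $U$ of $K_j$ that meet $L$ satisfy $\partial U\subseteq N(L)$ and $\|U\|\le2q$. Hence $g(U)\le2k-1$.

The vertices of $L_0=L\setminus T_j$ have had the same edges throughout the window, and these edges lie in $U$. Consider a neighbor of $L_0$ at the time of the rejection. It belongs to the present $N(L)$, or is a damaged vertex of $L$, or comes from a changed incidence of an edge in $U$. The last two kinds are counted by $g(U)$. At that time, therefore, $|N(L_0)|\le3k$ and $\mathrm{vol}(L_0)\le q+2k\le2q$. As $F\subseteq L_0$, this contradicts the rejection. ∎

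*Proof of Lemma 3.3.* We perform local search on $\Phi=\sum_X|\partial X|$. When an incidence $(v,e)$ changes, we break into single edges the group of $e$ and any group containing all other edges at $v$. No other group gains a boundary vertex, and $\Phi$ rises by $O(Q)$.

*Improvement.* Put $D=9k^2+6k$. Suppose we have $I$ with $|N(I)|\le3k$, $\mathrm{vol}(I)\le Q$ and $a(I)>D$. Start with $Y=E(I)$. While some group has $|\partial(X\setminus Y)|>|\partial X|$, replace $Y$ by $Y\setminus X$. By (1), this lowers $|\partial Y|$, so it happens at most $3k$ times. It happens only for regular $X$.

Now replace each group $X$ by $X\setminus Y$, and add the regular group $Y$. Consider the pairs $(X,v)$ with $v\in\partial X$, which $\Phi$ counts. All pairs with $v\in I$ disappear, except at most $9k^2$ that belong to the subtracted groups. At most two new pairs arise for each vertex of $\partial Y$. So $\Phi$ decreases, and there are $O(Q)$ improvements per change, amortized.

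*Seeds.* Define a graph $J$ on the vertices with $a(v)>0$. Join $u,v\in\partial X$ if $X$ contains a $u$–$v$ path with no internal vertex in $\partial X$. Call $v$ *heavy* if $a(v)>D$ or if $v$ lies in a wide edge of size more than $D+3k$. The other vertices of $J$ are *light*, and have degree at most $2D^2$.

A *seed* is either one heavy vertex or a $J$-connected set of $D+1$ light vertices. If Lemma 3.4 returns a set $I$ for a seed, then $a(I)>D$. In the case of a wide edge, this is because at most $3k$ of its vertices lie outside $I$, and each of its vertices also has a loop.

We store a family of disjoint rejected seeds. While some seed is disjoint from the family, we test it, and either improve or store it. We discard a stored seed when one of its vertices is alerted, changes type, or is light and changes its $J$-neighbors.

To find untested seeds, keep a list of the vertices affected or freed in these ways, and of new vertices. For a listed vertex, a breadth-first search of at most $D+1$ uncovered light vertices decides whether it lies in an available seed. The vertex leaves the list once it is covered or lies in no such seed. Each change, alert or improvement lists $\mathrm{poly}(Q)$ vertices; the vertices of a very large wide edge simply stay heavy. This proves the time bound.

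*The bound on $a(L)$.* Let $L$ be connected and small. By Lemma 3.5 it contains no stored seed. Every heavy vertex is a stored seed, so $L$ has none.

The set $L_J=L\cap V(J)$ is connected in $J$. Each of its $J$-neighbors either lies in $N(L)$ or lies in $\partial X$ for a regular group $X$ that has a vertex of $N(L)$ in $V(X)\setminus\partial X$. So it has at most $3k^2$ neighbors.

Each stored seed meeting $L_J$ contains one of these neighbors. Stored seeds therefore cover at most $3k^2(D+1)$ vertices of $L_J$. The uncovered vertices form components of size at most $D$. Unless there is only one such component, each is adjacent to a covered vertex of $L_J$. Thus $|L_J|=O(k^2D^4)$, and $a(L)\le D|L_J|=O(k^{12})$. ∎

## 4 Clusters

This section shows when a hypergraph can be replaced by a single edge on its boundary. Let $t$ be a parameter, to be chosen in Section 6, and set
$$c=400k^2\ell t,\qquad q=9rck,\qquad\eta=\frac1{4k},\qquad\sigma=\frac1{4k(k+1)A},\qquad\varepsilon=\frac\sigma q.$$

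A *cluster* is a hypergraph $K$ with a set $M$ of *marks*, each *soft* or *hard*. Let $\omega(v)$ be $0$, $1$ or $k$ when $v$ is unmarked, soft or hard, respectively. The *padded* cluster $K^+$ has one additional loop at every vertex, and $t$ further loops at every mark. A mark may have no other edges. In this section all notation refers to $K^+$.

We maintain the groups of Lemma 3.3 on $K^+$, and write
$$\beta(I)=a(I)+\sum_{e\in E(I),\ e\text{ wide}}|e|.$$

**Lemma 4.1.** There is a data structure for a cluster, with amortized time $\mathrm{poly}(k,\ell,t)$ per change or alteration of a mark, that on request gives one of three answers.

1. *Split.* It returns a nonempty $U\subseteq K^+$ with $\|U\|\le\|K^+\|/2$ and $c|\partial U|\le2\|U\|$, in additional amortized time $\|U\|\,\mathrm{poly}(k,\ell,t)$.
2. *Trim.* In additional time $O(z)$, it returns a nonempty vertex set $I$, every component of which contains a mark, and an integer $z\ge\mathrm{vol}(I)$ with
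$$\omega(I)-|N(I)\setminus M|\ \ge\ \eta|N(I)|+\sigma\beta(I)+\varepsilon z/(20\ell).\tag{2}$$
3. *Settled.* Every separation of $K$ of order less than $k$ can be changed, without raising its order, so that $V(K^+)$ misses one of the two sides. The change moves only unmarked vertices of $K$ and soft marks, and it moves soft marks only into the separator.

*Proof.* Splits come from Lemma 3.2. If there is none, we consult Lemma 3.1 with prices $p(v)=\max\{\omega(v),1\}+\eta$ and the following gains:

- one of the $t$ loops at each mark $v$ has gain $\omega(v)$;
- the additional loop at each vertex $v$ has gain $-\sigma a(v)$;
- each wide edge has gain $-\sigma|e|$;
- all other gains are zero.

If it reports $U$, put $I=V(U)\setminus\partial U$. Then $E(I)\subseteq U$ and $N(I)\subseteq\partial U$. Also $g(U)\le\omega(I)-\sigma\beta(I)+\omega(\partial U)$. Since $p(v)-\omega(v)$ equals $\eta$ for a mark and $1+\eta$ otherwise, (2) follows. Deleting the components of $I$ that have no marks preserves (2), and (2) forces $I\ne\emptyset$.

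Suppose both structures certify. Apply the second certificate to $E(I)$ together with the positive-gain loops on $N(I)$. For every small $I$ this gives
$$\omega(I)\le|N(I)\setminus M|+\eta k+\sigma\beta(I)+\varepsilon(q+k).\tag{3}$$

Let $(L,S,R)$ have order less than $k$. By symmetry, assume that the edges meeting $L$ have size at most $\|K^+\|/2$. Lemma 3.2 shows that their size is at most $q$. So every union of components of $L\cap V(K^+)$ is small.

Each component $L'$ has $a(L')\le A$. A wide edge meeting it has $|e|\le k|e\cap L'|$, and therefore $\beta(L')\le(k+1)A$. For a union $I$ of at most $k$ components, each of the last three terms in (3) is at most $1/4$. By integrality,
$$\omega(I)\le|N(I)\setminus M|<k.$$
It follows that fewer than $k$ components contain marks. Take $I$ to be their union. It has no hard mark, and $|I\cap M|\le|N(I)\setminus M|$.

Move $I\cap M$ into $S$. Move $N(I)\setminus M$ and all unmarked vertices of $L\cap V(K^+)$ into $R$. The order does not increase, and $V(K^+)$ now misses $L$. ∎

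Unmarked vertices will have no edges outside their cluster. The modification in the third case then remains valid in the whole hypergraph.

## 5 Chips

We now treat the pieces that are trimmed off clusters.

A *block* is a hypergraph with designated *ports*, whose other vertices are called *inner*. We require its edges to be connected through inner vertices: any two are joined by a sequence of edges in which consecutive ones share an inner vertex. A single edge, with all its vertices as ports, is a block. In a *block system*, an inner vertex of a block occurs in no other block.

Suppose some ports of a block system are declared *open*. A *chip* is a maximal set of blocks connected through non-open vertices. Its ports are its open vertices. Let $P$ be a second parameter, also chosen in Section 6.

**Lemma 5.1.** Let $Y$ be a chip with between $1$ and $P$ ports. In $\mathrm{poly}(\|Y\|,k,\ell)$ time we can compute a block $\widehat Y$, its *gadget*, with the same ports and with the following properties.

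- It has size $\mathrm{poly}(P,k)$, and $V(\widehat Y)\subseteq V(Y)$.
- Its adjacency graph is the torso of $Y$ on $V(\widehat Y)$.
- Every separation of $Y$ of order less than $k$ can be changed, on the non-open vertices of $Y$ only, into a separation of $\widehat Y$ of no larger order.

*Proof.* Turn edges into cliques, replace each port by $k$ twins, and apply Theorem 2.1 to the set of twins. Let $B$ consist of the ports and the non-port vertices of the resulting set. Then $|B|=O((Pk)^3)$.

Divide the edges of $Y$ into classes connected through vertices outside $B$. For each pair of vertices of $B$, equal or not, that occur together in a class, choose one such class. Add the set of its vertices in $B$ as an edge of $\widehat Y$. This gives the required torso and size.

The edges of $Y$ are connected through non-port vertices. So either there is just one class, or every class contains a non-port vertex of $B$ and these vertices are connected to each other without using ports. In both cases $\widehat Y$ is a block.

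Given a separation $(L,S,R)$ of $Y$ of order less than $k$, delete the twins of the ports in $S$. The non-port vertices of $S$ separate the twins of ports in $L$ from the twins of ports in $R$. Theorem 2.1 supplies a minimum such cut. It has fewer than $k$ vertices, so it contains no twin, because removing some but not all twins of a port is useless. Hence it lies in $B$, and it separates the same ports in the torso. ∎

**Packing.** Put $H=k+4kP^2\ell$. The procedure $\mathrm{Pack}(\mathcal Y)$ takes a set of blocks whose non-open vertices occur nowhere else.

1. If $\mathcal Y$ has more than $P$ open vertices or size more than $PQ$, *release* it: open all ports of its blocks and output these blocks unchanged.
2. Otherwise divide $\mathcal Y$ into chips, initially all *dormant*. A chip is a *witness* for each pair of its ports, including pairs of equal ports.
3. While some pair has between $1$ and $H-1$ dormant witnesses, make these witnesses *active*.
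4. Output the gadgets of the active chips. For each pair $u,v$ that still has dormant witnesses, output the *virtual edge* $\{u,v\}$ as a block.

The dormant chips of one call form a *family*, and witnesses are always counted within a family.

A dormant chip may later be *woken*, which removes it from its family. If a pair is left with fewer than $k$ dormant witnesses, we *retire* the pair by waking those witnesses and outputting their gadgets. This may retire further pairs. When no more chips need waking, we delete the virtual edges of the retired pairs. Thus every remaining virtual edge has at least $k$ dormant witnesses.

**Lemma 5.2.** The output of Pack has the same torso as its input on the previously open vertices. Unless Pack releases its input, the output has size at most $\rho=\mathrm{poly}(P,k,\ell)$. If $w$ chips are woken for reasons other than retirement, then retirements cause at most $w/\ell$ further wakings and deletions.

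*Proof.* The first claim follows from Lemma 5.1 and the definition of virtual edges. There are at most $P^2$ pairs and at most $HP^2$ active chips, which gives the second.

A waking decrements at most $P^2$ witness counts. A retirement requires at least $H-k$ decrements of its count, and causes at most $k$ wakings and deletions. For $f$ retirements we get $(H-k)f\le P^2(w+kf)$. Hence $kf\le w/\ell$. ∎

## 6 The Hierarchy

In this section we prove the following statement.

**Theorem 6.1.** A graph $G$ can be maintained under edge updates so that, given $x$ and $y$, we obtain an $(\{x,y\},k)$-sparsifier of $G$ of size $\mathrm{poly}(k,\ell)$. Each operation takes amortized time $\mathrm{poly}(k,\ell)$, where the initial edges count as insertions.

### 6.1 Algorithm

Let $m_0=2^dt^2$, where $d\ge1$ is the least integer for which $m_0\ge4\|G\|$. Put $m_i=m_0/2^i$. We start afresh when the initial and inserted edges together would exceed size $m_0$. It therefore suffices to bound the time between two such starts by $(m_0+\nu)\,\mathrm{poly}(k,\ell)$, where $\nu$ is the number of operations.

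**Levels.** Level $i\in\{0,\dots,d-1\}$ receives a block system $\mathcal B_i$ and outputs a block system $\mathcal B_{i+1}$. Let $G_i$ be the union of the blocks in $\mathcal B_i$. The system $\mathcal B_0$ has one block for each edge of $G$.

The level keeps a growing set of open vertices, none of which is inner in $\mathcal B_i$. It partitions $\mathcal B_i$ into *parts*: clusters, chips and single *free* blocks. We maintain three invariants.

- A non-open vertex occurs in only one part.
- All ports of a free block are open.
- The marks of a cluster are exactly the open vertices of its padded version.

The output consists of the *core edge* $M$ of each cluster with marks $M\ne\emptyset$, the gadgets of active chips, the virtual edges, and the free blocks. Every open vertex occurring in $G_i$ is then a port in $\mathcal B_{i+1}$. Moreover,
$$\text{open vertices adjacent in }G_i\text{ are adjacent in }G_{i+1}.\tag{4}$$

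**Phases.** When level $i$ begins a *phase*, no vertex is open and all its input forms one cluster without marks. Its output is then empty, and all higher levels also begin new phases. The phase *overflows* once it has output more than $m_{i+1}$ incidences in total.

**Updates.** An *update* to $\mathcal B_i$ removes at most one block and adds any number of blocks. Each port of an added block is either *fresh*, meaning just opened by the level below, or belongs to the update's *anchor*. If a block is removed, the anchor is its set of ports. Otherwise the anchor is either a set of pairwise adjacent ports, or the two ends of a new edge of $G$, which will be open at every level. A core edge is modified by listing only the incidences that change.

An update is applied to the part containing the removed block or, if there is none, to the part containing a non-open vertex of the anchor. That part contains the whole anchor, so it gains no open vertex. There are three cases.

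- *A cluster.* We change the cluster and output nothing. Its marks are retained even if they lose all their edges.
- *A chip.* We change it and call Pack. If it was active, the result replaces its gadget. If it was dormant, we wake it and add the result, anchored at its former ports. These are pairwise adjacent through virtual edges. Each waking or deletion caused by retirement is a further update.
- *A free block, or no part.* We open the fresh ports, make the added blocks free, and pass the update on. Its anchor remains valid by (4).

Updates are propagated upward immediately.

**Exposing vertices.** To cut through a block $X\in\mathcal B_i$, we must turn a set $Z$ of its inner vertices into ports. The procedure $\mathrm{Expose}(X,Z)$ returns blocks that replace $X$. Since $X$ has inner vertices, level $i-1$ holds it either as a free block or as the gadget of an active chip $Y$.

- If $X$ is free there, expose it one level lower. Make the resulting blocks free, open their ports, and return them.
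- Otherwise, recursively expose the vertices of $Z$ that are inner in blocks of $Y$, and substitute the results into $Y$. Then open $Z$ at level $i-1$, and return $\mathrm{Pack}(Y)$.

The procedure touches no cluster and no dormant chip. It calls Pack at most $d|Z|$ times. By Lemma 5.2 and induction, the returned blocks have the same torso as $X$ on the set $B$ consisting of $Z$ and the ports of $X$.

**Cutting a cluster.** Suppose the edges of a padded cluster are partitioned into *classes*. Let $Z$ be the set of vertices that occur in at least two classes. A block with no inner vertex in $Z$ lies within one class. For each other block $X$, we expose its inner vertices in $Z$. We then divide the returned blocks into *pieces* connected through vertices outside the set $B$ above.

If a piece contains a vertex $v\in B\setminus Z$, assign it to the class of $v$. Every other vertex of $B$ in the piece is joined to $v$ in $X$ by a path with no internal vertex in $B$, and hence none in $Z$. So that vertex already occurred in the class of $v$.

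All remaining pieces become free blocks, with their ports opened. Finally, open $Z$. The classes are now sets of blocks that share only vertices of $Z$. Padding loops are not part of these sets.

**Steps.** A level performs three kinds of *step*. Each outputs at most one update, apart from those caused by retirements.

- $\mathrm{Split}(U)$: cut with classes $U$ and $K^+\setminus U$. Both become clusters, and the vertices of $\partial U$ become hard marks in both. Only the smaller class is moved to a new data structure.
- $\mathrm{Trim}(I)$: cut with one class $K^+\setminus E(I)$, and one class $X\cap E(I)$ for each group $X$ meeting $E(I)$. The first class remains the cluster. It loses the marks in $I$, and the unmarked vertices of $N(I)$ become soft marks. Pack each other class.
- $\mathrm{Secure}(v)$, for a vertex open at all lower levels: open $v$. If it is unmarked or soft in a cluster, make it a hard mark there. If it was a non-open vertex of a chip, wake that chip if necessary and Pack it.

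A vertex is *secured* at a level if it is open and is hard in every cluster containing it. A vertex is soft in at most one cluster of a level, since only unmarked vertices become soft. So one Secure step secures $v$, and $v$ stays secured for the rest of the phase.

**Main loop.** For an operation on $x$ and $y$, repeat the first applicable action until none applies.

1. If a phase has overflowed, begin a new phase at the lowest such level.
2. If some cluster is not settled, perform the Split or Trim returned by Lemma 4.1. Only clusters changed since they were last settled need to be asked.
3. If $x$ or $y$ is not secured at every level, secure it at the lowest level where it is not.

Afterwards, answer a query by returning $G_d$, which has size at most $t^2$. For an insertion or deletion, send the update to level $0$.

### 6.2 Correctness

**Lemma 6.2.** When the main loop ends, each $G_{i+1}$ is an $(\{x,y\},k)$-sparsifier of $G_i$.

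*Proof.* For (S1), take a separation of $G_i$ of order less than $k$, and apply Lemma 4.1(3) to each cluster in turn. Each application moves vertices private to that cluster, or moves marks into the separator. So it preserves validity and the effect of earlier applications. It does not move $x$ or $y$, since they are secured. The separation now respects every core edge.

It also respects every virtual edge $\{u,v\}$. Indeed, one of the $k$ or more dormant witnesses has no non-open vertex in the separator, and this chip joins $u$ to $v$. Applying Lemma 5.1 to each active chip now gives a separation of $G_{i+1}$.

For (S2), take a separation of $G_{i+1}$. The open vertices of a cluster or dormant chip are pairwise adjacent in $G_{i+1}$, so they miss one side. Put its non-open vertices on the other side. For an active chip $Y$, each component of $Y-V(\widehat Y)$ has neighbors that are pairwise adjacent in $\widehat Y$, and can be placed in the same way. No open vertex moves, and the separator does not grow. ∎

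### 6.3 Running Time

Call a quantity *mild* if it is bounded by a fixed polynomial in $k$ and $\ell$, independently of $P$ and $t$. Note that $1/\eta$, $1/\sigma$ and $Q/t$ are mild.

**Lemma 6.3.** Consider a phase of level $i$ with $\tau$ Secure steps. Each of the following totals is at most a mild multiple of $m_i/t+\tau$:

- the number of steps that change the output;
- the sizes of the sets $Z$ used for cutting;
- the number of classes packed by Trim, and the sizes of the wide edges among them;
- the number of incidences added to core edges.

The sum of $\|U\|$ over splits and of $z$ over trims is at most $(m_i+\tau)\,\mathrm{poly}(k,\ell,t)$.

*Proof.* Steps are begun only when no phase has overflowed. So the level has received at most $m_i$ incidences before its last step. Let $\Lambda=\sum|\partial U|$ over splits, and let $\Lambda'=\sum|N(I)|$ over trims.

*Trims.* Consider the sum of $\omega$ over all marks of all clusters. Splits and Secure steps raise it by at most $2k\Lambda+k\tau$ in total. Updates from below do not affect it. A trim lowers it by the left side of (2). Hence
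$$\sum_{\text{trims}}\Big(\eta|N(I)|+\sigma\beta(I)+\frac{\varepsilon z}{20\ell}\Big)\le2k\Lambda+k\tau.\tag{5}$$
In particular, $\Lambda'\le8k^2\Lambda+4k^2\tau$.

*Splits.* Let $\Psi=\sum W\log_2(2W)$, summed over the padded sizes $W$ of the clusters. A split with $u=\|U\|$ produces sizes at most $u+u/(4\ell)$ and $W-u+u/(4\ell)$, because $(t+1)|\partial U|\le u/(4\ell)$. Here we account separately for blocks received from Expose. The first size is at most $5W/8$ and the second is at most $W$. So $\Psi$ falls by at least $u\log_2(8/5)-u/2\ge u/6$.

Any other unit increase of a padded size raises $\Psi$ by at most $2\ell$. A received incidence adds at most two units, and a mark created by Trim or Secure adds $t$. Therefore
$$\sum_{\text{splits}}\|U\|\le12\ell\big(2m_i+t(\Lambda'+\tau)\big).\tag{6}$$
Now $\Lambda\le(2/c)\sum\|U\|$ and $c=400k^2\ell t$. Substituting the bound on $\Lambda'$ gives $\Lambda\le0.48\Lambda+O(m_i/t+\tau)$. Thus $\Lambda=O(m_i/t+\tau)$, and (5) and (6) bound the sums in the last assertion.

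*The four totals.* At most $2\Lambda+\Lambda'+\tau$ marks are created, and each trim removes at least one. The smaller side of a split has at most $\|U\|/t+|\partial U|$ marks, and if it has none, the output does not change. These facts bound the first and last totals.

In a trim, $|Z|\le|N(I)|+a(I)$. A group meeting $E(I)$ either has a boundary vertex in $I$, or contains a whole component of $I$ among its non-boundary vertices. In the latter case a mark of $I$ belongs to this group alone. So there are at most $a(I)+|I\cap M|$ packed classes. Their wide edges have total size at most $\beta(I)$. Now apply (5). ∎

Let $\mathcal M$ be the sum of $m_i$ over all phases of all levels. Each operation secures two vertices per level, and each new phase repeats this at most once. Hence the sum of $m_i/t+\tau$ over all phases is at most
$$\mathcal S=3\mathcal M/t+2\ell\nu.$$

**Lemma 6.4.** The total number of updates and of calls to Pack is at most a mild multiple of $\mathcal S$.

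*Proof.* Blocks returned by Expose are consumed by the step that requested them, so we do not count them as updates. Let $u_i$ count the updates received by level $i$, and let $s_i$ count its output-changing steps. Each of these produces at most one update and one waking, apart from retirements. By Lemma 5.2,
$$u_{i+1}\le(1+1/\ell)(u_i+s_i).$$
Since $d\le\ell$, every $u_i$ is at most $3(\nu+\sum_js_j)$.

Pack is called at most once per update or Secure step, once per trimmed class, and at most $d$ times per exposed vertex. Lemma 6.3 bounds all of these. ∎

It remains to show that phases rarely overflow. Call an incidence *old* in a phase if it is in the level's input when the phase begins. Let $\Gamma$ count, over all levels and phases:

- the incidences of edges inserted into $G$;
- the incidences created in gadgets, virtual edges and core edges;
- the old incidences that are output in free blocks.

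A level outputs each received incidence at most once per phase. Every incidence that it outputs was therefore either counted in $\Gamma$ at that level, or was received during the phase. Tracing incidences downward shows that each level outputs at most $\Gamma$ incidences over all its phases.

Consequently, level $j$ overflows at most $\Gamma/m_{j+1}$ times. Each overflow begins phases whose budgets sum to at most $2m_j$. Thus
$$\mathcal M\le2m_0+4\ell\,\Gamma.\tag{7}$$

**Lemma 6.5.** Suppose $P\ge2(3k+Q/t)$. Then, for a mild $\alpha$,
$$\Gamma\le\alpha(\rho+Q/P)\,\mathcal S+\ell\,\Gamma/P.$$

*Proof.* By Lemmas 5.2, 6.3 and 6.4, the first two contributions to $\Gamma$ total at most a mild multiple of $\rho\mathcal S$.

Pieces freed while cutting a cluster have just been received, so they contain nothing old. An old incidence can therefore be output only when Pack releases it, after it has left a cluster in a trimmed class. Lemma 6.3 bounds those that left in wide edges. Every other class lies in a regular group and has at most $Q$ old incidences. Chips never merge, so the same is true of every chip descended from it.

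If a set is released because its size exceeds $PQ$, these old incidences are at most a $1/P$ fraction of it. Each level outputs at most $\Gamma$ incidences, so such releases contribute at most $\ell\Gamma/P$.

Otherwise the released set has more than $P$ open vertices. Its original group had at most $3k$ boundary vertices. It had at most $Q/t$ other marks, since each of those had $t$ loops in the group. So at least $P/2$ of the open vertices were opened afterwards: as non-boundary vertices of the group lying in $N(I)$, by Expose, or by Secure.

Let each such opening pay $2/P$ for each of these old incidences in the class or chip concerned. This costs at most $2Q/P$ per opening, and fully pays for every such release. By Lemma 6.3, the number of openings, over all levels, is at most a mild multiple of $\mathcal S$. ∎

*Proof of Theorem 6.1.* Lemma 6.2 and transitivity give correctness. Since $Q/t$ is mild, Lemma 6.5 gives a mild $\alpha'$ with
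$$\Gamma\le\alpha'\Big(\frac\rho t+\frac1P\Big)\mathcal M+\frac{\ell\,\Gamma}P+\nu\,\mathrm{poly}(k,\ell,P,t).$$
First choose $P=\mathrm{poly}(k,\ell)$ so that $P\ge32\alpha'\ell$, $P\ge4\ell$ and $P\ge2(3k+Q/t)$. The last condition can be met for all $t$ at once. This fixes $\rho$, which does not depend on $t$. Then choose $t=\mathrm{poly}(k,\ell)$ with $t\ge32\alpha'\ell\rho$.

Using (7), we obtain
$$\Gamma\le\frac{\mathcal M}{16\ell}+\frac\Gamma4+\nu\,\mathrm{poly}(k,\ell)\le\frac{m_0}{8\ell}+\frac\Gamma2+\nu\,\mathrm{poly}(k,\ell).$$
Thus $\Gamma$, $\mathcal M$ and $\mathcal S$ are all at most $(m_0+\nu)\,\mathrm{poly}(k,\ell)$. The estimates hold for every finite prefix of the execution, so they also show that the main loop terminates.

Finally, we add up the work. Initial inputs of phases have total size at most $\mathcal M$, and later inputs have total size at most $\ell\Gamma$. Lemma 6.3 bounds the edges moved by splits and trims, the marks created, and the time for reports. Each resulting change costs amortized $\mathrm{poly}(k,\ell)$ time by Lemma 4.1. A call to Pack costs $\mathrm{poly}(k,\ell)$ plus the size of what it releases, and Lemma 6.4 bounds the number of calls. Deletions are charged to the corresponding insertions. The total is $(m_0+\nu)\,\mathrm{poly}(k,\ell)$. ∎

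## 7 Vertex and Edge Connectivity

*Proof of Theorem 1.1.* If $xy$ is an edge, delete it for the duration of the query and add one to the answer, capping at $k$. So assume that $x$ and $y$ are nonadjacent.

Obtain the sparsifier of Theorem 6.1. By the Ford–Fulkerson algorithm, find in it a separation of minimum order with $x\in L$ and $y\in R$, or determine that none has order less than $k$. This takes $\mathrm{poly}(k,\ell)$ time. By (S1), (S2) and Menger's theorem, the result is $\min\{k,\kappa(x,y)\}$. When a separator is found, it is a minimum $x$–$y$ separator of $G$. ∎

*Proof of Theorem 1.2.* For each $j\le k$, use Theorem 1.1 to maintain a $j$-vertex connected graph consisting of $G$ and a set of *pending* edges. Initially, the pending edges are those missing edges that make $j$ fixed vertices adjacent to all others. There are at most $jn$ of them.

An edge deleted from $G$ becomes pending. An edge inserted into $G$ is added, or simply ceases to be pending. After initialization and after each update, repeat the following while a pending edge $xy$ exists.

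Delete $xy$ and query $x,y$. Any new vertex cut of size less than $j$ must separate $x$ from $y$. So, if the answer is at least $j$, the graph is still $j$-vertex connected and we discard the edge. Otherwise restore the edge, record the separator, and stop. This separator is also a vertex cut of $G$.

Thus $G$ is $j$-vertex connected exactly when no edge remains pending. The least $j$ with a pending edge gives $\kappa(G)=j-1$, together with a minimum cut. Each update creates at most one pending edge and causes at most one unsuccessful attempt per threshold, which proves the time bound.

For edge connectivity, replace each vertex by $k$ copies. Replace each edge $uv$ by a new vertex adjacent to all copies of $u$ and $v$. A minimal separator of size less than $k$ between a copy of $x$ and a copy of $y$ contains no copies of vertices. It is therefore an $x$–$y$ edge cut of $G$, and conversely each such edge cut gives a separator. An update to $G$ becomes $2k$ updates, so Theorem 1.1 answers pairwise queries. The argument with pending edges then applies unchanged to the global problem. ∎
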